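# The sharp Sobolev threshold for quasilinear Maxwell equations in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional quasilinear Maxwell system is locally well-posed in $H^s(\mathbb R^2)$ for $s>\sqrt{13}/2=1.8027\ldots$, for data of any size and with arbitrary electric charge. Schippa and Schnaubelt obtained $s>11/6=1.8333\ldots$ for zero charge. We also prove that the exponent $\sqrt{13}/2$ is sharp for every invertible nonlinear law in our class, including the Kerr law.

## 1. Introduction

Consider the Maxwell system
$$\partial_t\mathcal D=(\partial_2\mathcal H,-\partial_1\mathcal H),\qquad \partial_t\mathcal H=\partial_2\mathcal E_1-\partial_1\mathcal E_2,\qquad \mathcal E=\mathcal E(\mathcal D).$$
Put $v=(-\mathcal D_2,\mathcal D_1)$, $h=\mathcal H$ and $F(v)=(-\mathcal E_2,\mathcal E_1)$. The system for $u=(v,h)$ becomes
$$v_t=\nabla h,\qquad h_t=\operatorname{div}F(v).\tag{1.1}$$
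The charge $\rho=\operatorname{div}\mathcal D=\operatorname{curl}v$ is independent of time. We assume throughout:

**(A)** $F=\nabla W$ with $W\in C^\infty(\mathbb R^2)$, $F(0)=0$, and $a=\nabla^2W$ is positive definite at every point.

This covers the laws $\mathcal E=\psi(|\mathcal D|^2)\mathcal D$ of [SS], the Kerr law $\mathcal D=(1+|\mathcal E|^2)\mathcal E$, and anisotropic laws.

### Previous results

* For arbitrary data, (1.1) is well-posed for $s>2$ by the energy method [K, M].
* For $\rho=0$, Schippa and Schnaubelt [SS] proved well-posedness for $s>11/6$.
* Burq and Schippa [BS, Theorem 1.3] treated the Kerr law on planar domains for $s>11/6$. They require small data and $\rho\in H^{\tilde s}$ with $\tilde s>13/12$. A general $H^s$ datum only has $\rho\in H^{s-1}$.
* For $\rho=0$, the system reduces to the scalar equation $\phi_{tt}=\operatorname{div}F(\nabla\phi)$. The theorem of Smith and Tataru [ST2], in the form stated in [AIT], then gives the exponent $7/4$. I regard this special case as known and do not improve it. Counterexamples at $7/4$ for related equations are in [O, ACY].
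* For the analogous two-dimensional compressible Euler system, Zhang [Z] reaches $s>7/4$ when the vorticity lies in $H^{3/2}$ and has gradient in $L^8$.

To my knowledge, well-posedness of (1.1) for unrestricted $H^s$ data was not known for any $s\le2$, and ill-posedness was not known for any $s>7/4$.

### New results

Let $s_*=\sqrt{13}/2$ and $\partial=(\partial_t,\nabla)$.

**Theorem 1.** Let $s>s_*$ and $R>0$. There is $T>0$ such that for every $u_0$ with $\|u_0\|_{H^s}\le R$, system (1.1) has a unique solution $u\in C([0,T];H^s)$ with $u(0)=u_0$. It satisfies
$$\|u\|_{L^\infty H^s}+\|\partial h\|_{L^4L^\infty}\lesssim_R\|u_0\|_{H^s}.$$
On this ball the solution map is continuous in $H^s$ and Lipschitz in $L^2$.

**Theorem 2.** Suppose that $F$ is nonlinear and onto, and let $1<s<s_*$. There is a stationary solution $(b_0,0)\in C_c^\infty$ with the following property. For every $\varepsilon>0$ there is $u_0\in H^\infty$ with $\|u_0-(b_0,0)\|_{H^s}<\varepsilon$ for which (1.1) has no solution $u\in C([0,\varepsilon];H^s)$ with $\|u\|_{L^\infty H^s}\le1/\varepsilon$.

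If $F$ is not linear on any neighbourhood of $0$, as for the Kerr law, one can take $b_0=0$.

Thus Theorem 1 lowers the exponent of [SS] and removes the condition on the charge. Theorem 2 shows that the exponent cannot be lowered further. In particular, the Smith–Tataru exponent $7/4$ fails for the full system. The endpoint $s=s_*$ is left open.

### Method

The exponent comes from a waveguide. A static charge can create a guide of width $\mu^{-1}$ that traps waves of frequency $\lambda$ and has $H^s$ norm $\lambda^{-2}\mu^{s+3/2}$. A trapped pulse of unit $H^s$ norm has gradient $\lambda^{3/2-s}\mu^{1/2}$. Both quantities can equal $1$ exactly when $s^2=13/4$.

With rough charges, $\nabla v$ need not lie in $L^1L^\infty$. We therefore use only $\partial h$ as a control quantity, and handle the static part of $\nabla v$ by local energy decay and a trace inequality.

Several ideas are borrowed. Coefficient truncation on short time intervals is due to Bahouri–Chemin [BC] and Tataru [T]. The curvature cancellation (3.3) goes back to Klainerman–Rodnianski [KR]. The wave packets and tube counting in Section 3 follow [ST2]. Linear waveguide counterexamples appear in [SSo, ST1]. All that we need of these methods is proved below.

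### Notation

Set $\sigma=4s_*-7$ and $\kappa=2-s_*$. Then $\kappa<\frac15<\sigma<\frac13$ and $(1+\sigma)(s_*-\frac12)=2(1-\sigma)$. To a frequency $\lambda\ge1$ we attach
$$\ell=\lambda^{-\sigma},\qquad \mu_0=(\lambda/\ell)^{1/2},\qquad \mu_1=\lambda\ell .$$
These satisfy
$$\mu_0^{s_*-1/2}=\mu_1=\ell^2\mu_0^2,\qquad \mu_1^\kappa\le\ell^{-1}\le\mu_0\le\mu_1\le\ell^{-1}\mu_0.\tag{1.2}$$
We write $f_\mu=P_\mu f$, $\mu\in2^{\mathbb N_0}$, for a Littlewood–Paley decomposition in $x$. For $\mu\ge2$ the symbol of $P_\mu$ is $\chi_0(\xi/\mu)$, supported in $\mu/2\le|\xi|\le2\mu$. The disc of centre $x$ and radius $r$ is $\mathbb B(x,r)$, and $\mathbb B_r=\mathbb B(0,r)$. Finally, $\xi^\perp=(-\xi_2,\xi_1)$.

## 2. Stability in $L^2$

We use the relative energy method of Dafermos and DiPerna.

**Lemma 2.1.** Let $u,\bar u\in C([0,T];H^s)$ with $s>1$. Suppose $u$ solves (1.1), while $\bar v_t=\nabla\bar h$ and $\bar h_t=\operatorname{div}F(\bar v)+r$. Then
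$$\|u-\bar u\|_{L^\infty L^2}\le Ce^{C\|\nabla\bar h\|_{L^1L^\infty}}\big(\|u(0)-\bar u(0)\|_2+\|r\|_{L^1L^2}\big),$$
where $C$ depends only on $W$ and on bounds for $|v|$ and $|\bar v|$.

*Proof.* The quantity
$$\mathcal I=\int\tfrac12(h-\bar h)^2+W(v)-W(\bar v)-F(\bar v)\cdot(v-\bar v)\,dx$$
is comparable to $\|u-\bar u\|_2^2$. Integration by parts gives
$$\mathcal I'=\int\nabla\bar h\cdot\big[F(v)-F(\bar v)-a(\bar v)(v-\bar v)\big]-r(h-\bar h)\,dx.$$
Apply Gronwall's inequality. ∎

## 3. A linear Strichartz estimate

Let $I$ be a compact interval. Let $g$ be a smooth symmetric matrix on $I\times\mathbb R^2$ with bounded derivatives, and put $\Box=\partial_t^2-g^{ij}\partial_i\partial_j$. A *ray* is the spatial part $x(t)$, $t\in I$, of a solution of Hamilton's equations for $\pm|\xi|_g=\pm(g^{ij}\xi_i\xi_j)^{1/2}$.

**Proposition 3.1.** Fix $A\ge1$ and $\epsilon>0$. Let $N$ be large and $\delta=N^{-\epsilon}$. Suppose that $A^{-1}\le g\le A$ and that, for a continuous function $m\ge1$,
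$$|\partial g|\le A,\qquad|\nabla\partial g|\le AN^{1/2}m(t),\qquad\int_Im\,dt\le A\delta.\tag{3.1}$$
Suppose also that every ray contained in $\mathbb B_{12}$ satisfies
$$\int_I\big(|\Box g|+N^{-1/2}|\nabla\Box g|\big)(t,x(t))\,dt\le A\delta.\tag{3.2}$$
If $f$ has spatial frequencies in $N/2\le|\xi|\le2N$, then for every $t_1\in I$,
$$\|\partial f\|_{L^4_IL^\infty(\mathbb B_1)}\lesssim N^{3/4}\big(\|\partial f(t_1)\|_{L^2(\mathbb B_5)}+\|\Box f\|_{L^1_IL^2(\mathbb B_5)}\big)+\|\langle x\rangle^{-3}\partial f\|_{L^4_IL^2}.$$

*Proof.* Note that $|I|\lesssim\delta$. Choose $t_0\in I$ minimizing $m$. In Steps 1–3 we treat the sign $+$; the other sign is analogous.

**Step 1: wave fronts.** For a unit vector $\omega$, use coordinates $(y,z)=(x\cdot\omega^\perp,x\cdot\omega)$. For a slope $p$, put
$$\nu=(-p,1),\qquad e=(1,p),\qquad H(t,x,p)=|\nu|_g,\qquad\mathbf n=g\nu/H=(-H_p,\,H-pH_p).$$
Rays with conormal $\nu$ solve $\dot x=\mathbf n$, $\dot p=e\cdot\nabla H$.

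Write a variation of $x$ as $Ye+Z(0,1)$, and let $\Pi$ be the variation of $p$. Linearization gives $\dot Z=H_zZ$. When $Z=0$ it also gives
$$\dot Y=-(e\cdot\nabla H_p)Y-H_{pp}\Pi,\qquad\dot\Pi=\nabla^2H(e,e)\,Y+(H_z+e\cdot\nabla H_p)\Pi.$$

We have $g=\mathbf n\otimes\mathbf n+c\,e\otimes e$ with $c=\det g/H^2$. Hence, with $p$ held fixed,
$$c\,\nabla^2H(e,e)=H_{tt}-\nabla^2H(\mathbf n,\mathbf n)-\Box H.$$
Set $\Gamma=c^{-1}(H_t-\mathbf n\cdot\nabla H)$, which is bounded. Along a ray the chain rule yields
$$\nabla^2H(e,e)=\dot\Gamma+R_1(g,p)\cdot\Box g+R_2(g,\partial g,p).\tag{3.3}$$
Here and below the $R_j$ are fixed smooth functions. Thus $(Y,\Pi-\Gamma Y)$ solves a linear system with matrix
$$\mathbf M=R_3(g,p)\cdot\Box g+R_4(g,\partial g,p).$$
By (3.1) and (3.2), its fundamental matrix is $\mathrm{Id}+O(\delta)$.

Launch rays at time $t_0$ from $(y_0,r)\in[-8,8]^2$ with $p=0$. The variation in $y_0$ has $Z=0$, $Y=1+O(\delta)$ and $\Pi=O(1)$. Consequently
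$$\int_I|\partial_{y_0}\mathbf M|\,dt\lesssim N^{1/2},\qquad|\partial_{y_0}\Gamma|\lesssim N^{1/2}m(t).$$
Differentiate the linear system in $y_0$ and use $m(t_0)\le m(t)$. This gives $|\partial_{y_0}Y|+|\partial_{y_0}\Pi|\lesssim N^{1/2}m(t)$.

For fixed $r$, the rays therefore sweep out a graph $z=\Phi(t,y;r)$ with $\Phi_y=p$, $\Phi_t=H$ and $\Phi_{yy}=\Pi/Y$. The variation in $r$ gives $\partial_r\Phi=Z$. Differentiating $\Phi_t=H$ to control time derivatives, we obtain
$$\partial_r\Phi=1+O(\delta),\qquad|\Phi_y|\lesssim\delta,\qquad|\partial^2_{t,y}\Phi|\lesssim1,\qquad|\partial_y\partial^2_{t,y}\Phi|\lesssim N^{1/2}m(t).\tag{3.4}$$

These graphs foliate $I\times\mathbb B_7$. Let $\phi_\omega$ equal $r$ on the leaf with parameter $r$. Then $\partial_t\phi_\omega=-|\nabla\phi_\omega|_g$ and $|\nabla\phi_\omega|\approx1$. At each point $(t,x)$,
$$\omega\mapsto\nabla\phi_\omega/|\nabla\phi_\omega|\ \text{ is a circle diffeomorphism with derivative }1+O(\delta).\tag{3.5}$$
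Indeed, the inverse map follows a ray through $(t,x)$ to time $t_0$ and records its conormal direction. It is $O(\delta)$-close to the identity. Its variation has $(Y,Z,\Pi)=(0,0,1)$ at time $t$, and hence $\Pi=1+O(\delta)$ at time $t_0$.

**Step 2: tubes.** Let $\Omega$ be a maximal $N^{-1/2}$-separated set of directions. We use indices $\mathsf T=(\omega,x_0)\in\Omega\times\mathbb B_6$, and let $d\mathsf T$ be counting measure times $N^{3/2}dx_0$. Let $\Phi_{\mathsf T}$ be the leaf through $(t_0,x_0)$, and let $y_{\mathsf T}(t)$ be the $y$-coordinate of the corresponding ray. Put
$$\zeta=z-\Phi_{\mathsf T}(t,y),\qquad\eta=y-y_{\mathsf T}(t).$$
Let $1_{\mathsf T}$ be the indicator of the tube $\{|\zeta|\le N^{-1},\ |\eta|\le N^{-1/2}\}$. Since $\partial_r\Phi\approx1$ and $Y\approx1$,
$$N^{3/2}\int1_{(\omega,x_0)}(t,x)\,dx_0\lesssim1\quad\text{for each }\omega.\tag{3.6}$$

We claim that for points $X_1,X_2$ with times $\tau_1<\tau_2$,
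$$\int1_{\mathsf T}(X_1)1_{\mathsf T}(X_2)\,d\mathsf T\lesssim(\tau_2-\tau_1)^{-1/2}.\tag{3.7}$$
We may restrict $\omega$ to a short arc. Suppose that tubes in three ordered directions $\omega_1,\omega_2,\omega_3$, with gaps at least $\theta$, contain both points. Writing $\phi_i=\phi_{\omega_i}$, we have $|\phi_i(X_2)-\phi_i(X_1)|\lesssim N^{-1}$.

Follow the $\omega_2$-ray from $X_1$ to a point $X'$ at time $\tau_2$. Along it,
$$\tfrac d{dt}\phi_i=-|\nabla\phi_i|_g+g(\nabla\phi_i,\nabla\phi_2)/|\nabla\phi_2|_g.$$
This vanishes for $i=2$. By (3.5) it is at most $-c'\theta^2$ for $i=1,3$, with $c'>0$.

The level curve of $\phi_2(\tau_2,\cdot)$ through $X'$ contains a point $X''$ within $O(N^{-1})$ of $X_2$. By (3.5), $\phi_1$ and $\phi_3$ are monotone in opposite senses along this curve. So for one $i\in\{1,3\}$,
$$\phi_i(X'')\le\phi_i(X')\le\phi_i(X_1)-c'\theta^2(\tau_2-\tau_1).$$
Hence $\theta^2(\tau_2-\tau_1)\lesssim N^{-1}$. At most $O((\tau_2-\tau_1)^{-1/2})$ directions can therefore occur, and (3.6) gives (3.7).

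Write $\|c\|$ for the norm in $L^2(d\mathsf T)$. The $TT^*$ argument with (3.7) and the Hardy–Littlewood–Sobolev inequality gives the first bound below. Cauchy–Schwarz and (3.6) give the second:
$$\Big\|\int|c_{\mathsf T}|1_{\mathsf T}\,d\mathsf T\Big\|_{L^4L^\infty}\lesssim\|c\|,\qquad\Big\|\int|c_{\mathsf T}|1_{\mathsf T}\,d\mathsf T\Big\|_{L^\infty L^2}\lesssim N^{-1/2}\|c\|.\tag{3.8}$$

**Step 3: almost orthogonality.** Fix $t$ and $\psi_0\in C_c^\infty(-1,1)$ with $\int\psi_0=0$. Let $G_{\mathsf T}=N^{3/4}\psi_0(N\zeta)b_{\mathsf T}$. Here $b_{\mathsf T}$ is smooth and vanishes for $|\eta|\ge N^{-1/2}$, and on the tube $|b_{\mathsf T}|\lesssim1$ and $|\nabla b_{\mathsf T}|\lesssim N^{1/2}m(t)$. We claim
$$\Big\|\int c_{\mathsf T}G_{\mathsf T}\,d\mathsf T\Big\|_2^2\lesssim m(t)\log N\,\|c\|^2.\tag{3.9}$$

Restrict again to a short arc, and consider two tubes with $\theta=|\omega-\omega'|\gg N^{-1/2}$. By (3.4) and interpolation, the slopes of two leaves at distance $O(N^{-1})$ differ by $O(N^{-1/2})$. So (3.5) shows that $J=\nabla^\perp\zeta\cdot\nabla\zeta'$ satisfies $|J|\approx\theta$ on the intersection of the tubes. Also $|\nabla J|\lesssim1$.

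The field $\nabla^\perp\zeta$ is divergence free and annihilates $\zeta$. Integrate by parts once along it, using the compactly supported primitive of $\psi_0$ in the factor $\psi_0(N\zeta')$. This gains a factor $(N\theta)^{-1}(N^{1/2}m(t)+\theta^{-1})$. Hence
$$|\langle G_{\mathsf T},G_{\mathsf T'}\rangle|\lesssim\frac{m(t)}{1+N^{1/2}\theta}\,N^{3/2}\int1_{\mathsf T}1_{\mathsf T'}\,dx.$$
For $\theta\lesssim N^{-1/2}$ this bound is immediate. Each tube has spatial area $O(N^{-3/2})$, so (3.6) and Schur's test give (3.9).

**Step 4: a parametrix.** Fix $w\in C_c^\infty(-1,1)$ with $\hat w\ne0$ on $[-10,10]$, and put $\psi=w'$. For each sign define
$$f^\pm_{\mathsf T}=N^{-1/4}\psi(N\zeta)\,w(N^{1/2}\eta).$$
Then $|\partial f^\pm_{\mathsf T}|\lesssim N^{3/4}1_{\mathsf T}$. With $\langle\zeta,\eta\rangle_g=\zeta_t\eta_t-g(\nabla\zeta,\nabla\eta)$, we compute
$$\begin{aligned}N^{-3/4}\Box f^\pm_{\mathsf T}={}&N\langle\zeta,\zeta\rangle_g\psi''w+\psi'\big[w\,\Box\zeta+2N^{1/2}\langle\zeta,\eta\rangle_gw'\big]\\&+\psi\big[\langle\eta,\eta\rangle_gw''+N^{-1/2}w'\,\Box\eta\big].\end{aligned}$$
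The eikonal equation gives, with $\nu=(-\Phi_y,1)$,
$$\langle\zeta,\zeta\rangle_g=-\zeta\int_0^1(\partial_zg)(t,y,\Phi+\vartheta\zeta)(\nu,\nu)\,d\vartheta.$$
The function $\langle\zeta,\eta\rangle_g$ is uniformly Lipschitz in $x$ and vanishes on the central ray. Also $\Box\eta=-\ddot y_{\mathsf T}=O(1)$, and (3.4) controls $\Box\zeta$ and its gradient.

Every term thus has the form treated in Step 3, with $\psi_0$ equal to $r\psi''(r)$, $\psi'$ or $\psi$. All three have mean zero. By (3.8), (3.9) and (3.1), a superposition $U$ of packets with $\|c\|\lesssim1$ satisfies
$$\|\partial U\|_{L^4_IL^\infty}\lesssim N^{3/4},\qquad\|\Box U\|_{L^1_IL^2}\lesssim\delta\log N.\tag{3.10}$$

Now take Cauchy data at $t_0$ with energy $O(1)$ and frequencies in $N/8\le|\xi|\le8N$. Put $\Psi_\omega=N^{-1/4}\psi(Nz)w(N^{1/2}y)$. At time $t_0$:

* $\frac12(f^+_{\mathsf T}+f^-_{\mathsf T})$ has data $(\Psi_\omega(x-x_0),\,0)$;
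* $\frac12(f^-_{\mathsf T}-f^+_{\mathsf T})/|\omega|_{g(t_0,x_0)}$ has data $(0,\ \partial_z\Psi_\omega(x-x_0)+O(N^{1/4}1_{\mathsf T}))$.

Split the data into disjoint frequency sectors, each within angle $N^{-1/2}$ of a direction $\omega\in\Omega$. On such a sector, $|\widehat\Psi_\omega|\approx N^{-7/4}$ and $|\widehat{\partial_z\Psi_\omega}|\approx N^{-3/4}$. Dividing by these symbols represents the data as superpositions of translates of $\Psi_\omega$ and $\partial_z\Psi_\omega$, with $\|c\|\lesssim1$.

Translates with $x_0\notin\mathbb B_6$ do not meet $\mathbb B_5$, and we discard them. By the second bound in (3.8), the resulting $U$ satisfies (3.10) and matches the data on $\mathbb B_5$ up to $O(N^{-1/4})$ in the energy norm.

**Step 5: conclusion.** Take $\chi\in C_c^\infty(\mathbb B_3)$ equal to $1$ on $\mathbb B_2$. Let $S,S',S''$ be smooth frequency cutoffs at scale $N$, supported in $N/8\le|\xi|\le8N$. Choose $S=1$ on $N/2\le|\xi|\le2N$, and each later cutoff equal to $1$ near the support of the previous one.

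Put $\mathcal N(f)=\|S(\chi\partial f)\|_{L^4_IL^\infty}$. Let $C_*$ be the best constant in $\mathcal N(f)\le C_*\|\partial f(t_0)\|_2$ among all solutions of $\Box f=0$. It is finite by the energy and Bernstein inequalities. The energy inequality and Duhamel's formula give, for all $f$ and $t_1\in I$,
$$\mathcal N(f)\lesssim C_*\big(\|\partial f(t_1)\|_{L^2(\mathbb B_5)}+\|\Box f\|_{L^1_IL^2(\mathbb B_5)}\big).\tag{3.11}$$
The localization to $\mathbb B_5$ uses finite propagation speed, after subtracting from $f$ the mean of $f(t_1)$ over $\mathbb B_5$.

Let $\Box f=0$ and $\|\partial f(t_0)\|_2=1$. Split $f=f'+f''$ by applying $S''$ and $1-S''$ to its data. Step 4 and (3.11) give
$$\mathcal N(f')\lesssim N^{3/4}+C_*(N^{-1/4}+\delta\log N).$$
The function $S'f''$ has zero data. Since $g$ is uniformly Lipschitz, $\Box S'f''=[S',g^{ij}]\partial_i\partial_jf''$ is $O(\delta)$ in $L^1_IL^2$. Moreover $S\chi(1-S')$ is uniformly bounded from $L^2$ to $L^\infty$. Thus $\mathcal N(f'')\lesssim1+C_*\delta$.

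For large $N$ we conclude that $C_*\lesssim N^{3/4}$. Finally, if $f=Sf$, then on $\mathbb B_1$ we have $\partial f=S(\chi\partial f)+O(\|\langle x\rangle^{-3}\partial f\|_2)$. The proposition follows from (3.11). ∎

## 4. Energy estimates with rough charge

In Sections 4 and 5, $u\in C([0,T];H^\infty)$ solves (1.1). We put
$$B(t)=1+\sum_\mu\|\partial h_\mu(t)\|_\infty$$
and assume
$$\|u\|_{L^\infty H^{s_*}}\le M,\qquad\|B\|_{L^2(0,T)}\le1.\tag{4.1}$$
Implicit constants may depend on $M$. We write $a=a(v)$ and $\mathcal L=\partial_t^2-\partial_ia^{ij}\partial_j$, so that $\mathcal Lh=0$. Sobolev embedding and (1.1) give
$$\|\partial u\|_{L^\infty L^{2/\kappa}}\lesssim1,\qquad|v(t,x)-v(t,y)|\lesssim|x-y|^{1-\kappa},\qquad\|\rho\|_{H^{s_*-1}}\lesssim1.\tag{4.2}$$

Call a positive measure $\mathfrak m$ on $\mathbb R^2$ *admissible* if $\mathfrak m(\mathbb B(x,r))\le r$ for all $x,r$. Put $\mathsf M_\mu f=|f|*(\mu^2\langle\mu\,\cdot\rangle^{-10})$. For admissible $\mathfrak m$, Cauchy–Schwarz and Fubini give the trace inequality
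$$\int_{\mathcal O}(\mathsf M_\mu f)^2\,d\mathfrak m\lesssim\mu\int|f(y)|^2\langle\mu\operatorname{dist}(y,\mathcal O)\rangle^{-5}\,dy.\tag{4.3}$$
We use the translation-invariant norm
$$\|w\|_X=\|w\|_{L^\infty L^2}+\sup_{x,r}r^{-1/2}\|w\|_{L^2([0,T]\times\mathbb B(x,r))}.$$
If $\|w\|_X\le1$, the measure $(\int_0^T|w|^2dt)\,dx$ is admissible.

For $\mu\ge2$ and a parameter $\zeta$ in a bounded subset of $\mathbb R^2$, define a kernel by
$$\widehat{K^\zeta_\mu}(\xi)=-i\chi_0(\xi/\mu)\frac{\xi}{a(\zeta)\xi\cdot\xi}.$$
It has the form $\mu K^\zeta(\mu x)$, where $K^\zeta$ is Schwartz and smooth in $\zeta$.

**Lemma 4.1.** For $k=0,1$,
$$|\nabla^k(v_\mu-K_\mu^\zeta*h_t)(t,x)|\lesssim\mu^k\big(\mu^{-1}\mathsf M_\mu\rho_\mu(x)+|v(t,x)-\zeta|^2+\mu^{2\kappa-2}\big).\tag{4.4}$$
Moreover, for every $w$,
$$\big\||\partial a|\,w\big\|_{L^2L^2}\lesssim\|w\|_X.\tag{4.5}$$

*Proof.* Let $A=a(\zeta)$. The identity
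$$(A\xi\cdot\xi)\hat v=(A\xi\cdot\hat v)\,\xi+(\xi^\perp\cdot\hat v)(A\xi)^\perp$$
gives $v_\mu=K^\zeta_\mu*\operatorname{div}(Av)+\tilde K^\zeta_\mu*\rho_\mu$, with $\tilde K^\zeta_\mu$ a kernel of the same type. Next,
$$\operatorname{div}(Av)=h_t-\operatorname{div}\big[F(v)-F(\zeta)-A(v-\zeta)\big].$$
At $(t,y)$ the bracket is $O(|v(t,x)-\zeta|^2+|x-y|^{2-2\kappa})$. Moving the divergence onto the kernel proves (4.4).

Take $k=1$ and $\zeta=v(t,x)$, and sum over $\mu$. Since also $v_t=\nabla h$, we get
$$|\partial v|\lesssim B(t)+\sum_\mu\mathsf M_\mu\rho_\mu(x).$$
Now (4.5) follows from (4.1), (4.3) and $\sum_\mu\mu^{1/2}\|\rho_\mu\|_2\lesssim1$. ∎

**Lemma 4.2 (local energy decay).** We have $\|\partial h_\lambda\|_X\lesssim\|\partial h_\lambda(0)\|_2+\|\mathcal Lh_\lambda\|_{L^1L^2}$.

*Proof.* Write $f=h_\lambda$, and let $E$ denote the right side. Since $|\partial_ta|\lesssim B$, the energy inequality gives $\|\partial f\|_{L^\infty L^2}\lesssim E$. For $\lambda=1$, Bernstein's inequality finishes the proof.

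For $\lambda\ge2$, let $Y$ be the supremum in the definition of $\|\partial f\|_X$, restricted to $r\ge C_0/\lambda$. Here $C_0$ is a large constant. For such $r$, put
$$\varphi=(r^2+|x-x_0|^2)^{1/2},\qquad q=\tfrac12a^{ij}\partial_i\partial_j\varphi-c\,r^2\varphi^{-3}.$$
Multiply $\mathcal Lf$ by the Morawetz multiplier $a\nabla\varphi\cdot\nabla f+qf$ and integrate by parts. Since $|q|\lesssim\lambda$, the boundary and forcing terms are $O(E^2)$. The main bulk term is
$$\nabla^2\varphi(a\nabla f,a\nabla f)+c\,r^2\varphi^{-3}(f_t^2-a\nabla f\cdot\nabla f).$$
Because $\nabla^2\varphi\ge r^2\varphi^{-3}$, this is $\gtrsim r^2\varphi^{-3}|\partial f|^2$ for a small fixed $c>0$.

The remaining bulk terms are bounded by a multiple of
$$|\partial a|\,|\partial f|\,(|\partial f|+\lambda|f|)+\varphi^{-2}|f||\partial f|.$$
By (4.5), the first integrates to $O(E\|\partial f\|_X)$. For the second, write $\lambda f$ as the convolution of $\nabla f$ with a kernel bounded in $L^1$, and sum over dyadic annuli about $x_0$. The result is $O((\lambda r)^{-1}Y^2)$. Hence
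$$Y^2\lesssim E^2+E\|\partial f\|_X+C_0^{-1}Y^2.$$
Fix $C_0$ large enough to absorb the last term. Frequency localization gives $|\partial f|^2\lesssim\mathsf M_\lambda(|\partial f|^2)$, so $\int_0^T|\partial f(t,x)|^2dt\lesssim\lambda Y^2$ for each $x$. This controls the smaller discs. Thus $\|\partial f\|_X\lesssim E+Y$, and the lemma follows. ∎

Define $E_\lambda=\|\partial h_\lambda\|_X+\|\mathcal Lh_\lambda\|_{L^1L^2}$.

**Lemma 4.3.** Let $r\ge s_*$. If $T$ is small in terms of $M$ and $r$, then
$$\Big(\sum_\lambda\lambda^{2r-2}E_\lambda^2\Big)^{1/2}+\|u\|_{L^\infty H^r}\lesssim\|u(0)\|_{H^r}.$$

*Proof.* We first prove the fixed-time elliptic estimate
$$\|v\|_{H^r}\lesssim\|\rho\|_{H^{r-1}}+\|h_t\|_{H^{r-1}}+\|v\|_2.\tag{4.6}$$
Use Meyer's telescoping formula $F(v)=\sum_\nu a_{(\nu)}v_\nu$, where $a_{(\nu)}=\int_0^1a(v_{<\nu}+\vartheta v_\nu)\,d\vartheta$. The matrices $a_{(\nu)}$ are bounded in $C^{1-\kappa}$. They satisfy $|a_{(\nu)}-a|\lesssim\nu^{\kappa-1}$ and $|\nabla^ka_{(\nu)}|\lesssim\nu^{k+\kappa-1}$ for $k\ge1$. Therefore
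$$\|P_\lambda F(v)-av_\lambda\|_2\lesssim\lambda^{\kappa-1}\sum_\nu\min(1,\nu/\lambda)^{r+1}\|v_\nu\|_2.$$
For $\lambda\ge2$, write $v_\lambda=\nabla\varphi+v'$ with $\|v'\|_2\lesssim\lambda^{-1}\|\rho_\lambda\|_2$. Testing $\operatorname{div}P_\lambda F(v)=P_\lambda h_t$ against $\varphi$ gives
$$\|v_\lambda\|_2\lesssim\lambda^{-1}\big(\|\rho_\lambda\|_2+\|P_\lambda h_t\|_2\big)+\|P_\lambda F(v)-av_\lambda\|_2.$$
Summation yields (4.6) with $\|v\|_{H^{r-1+\kappa}}$ in place of $\|v\|_2$. Interpolation then gives (4.6).

Next, $\mathcal Lh_\lambda=\partial_i[P_\lambda,a^{ij}]\partial_jh$. If $k_\lambda$ is the kernel of $P_\lambda$, then
$$\partial_i[P_\lambda,a]w(x)=\int\partial_ik_\lambda(y)\big(a(x-y)-a(x)\big)w(x-y)\,dy-\partial_ia(x)\,P_\lambda w(x).$$
Express the difference of $a$ as an integral of $\nabla a$ over a segment. By (4.5) and translation invariance of $X$, the whole expression is $O(\|w\|_X)$ in $L^2L^2$.

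We apply this to $w=\nabla h_{\ge\lambda/8}$. In the contribution of $h_{<\lambda/8}$, only frequencies of $a$ comparable to $\lambda$ occur. Thus
$$\|\mathcal Lh_\lambda\|_{L^1L^2}\lesssim T^{1/2}\sum_{\nu\ge\lambda/8}E_\nu+\int_0^TB\,\lambda\sum_{\nu\approx\lambda}\|P_\nu a\|_2\,dt,$$
where the last term is present only for $\lambda\ge16$.

Let $\Sigma$ be the square-summed norm in the statement. Lemma 4.2, Minkowski's inequality and the Moser composition estimate give
$$\Sigma\lesssim\|u(0)\|_{H^r}+T^{1/2}\big(\Sigma+\|v\|_{L^\infty H^r}\big).$$
By (4.6), conservation of $\rho$, and Lemma 2.1 with $\bar u=0$, we also have $\|u\|_{L^\infty H^r}\lesssim\Sigma+\|u(0)\|_{H^r}$. For small $T$ these two inequalities prove the lemma. ∎

## 5. The Strichartz estimate for the magnetic field

**Proposition 5.1.** Under (4.1), for every $\epsilon>0$,
$$\|\partial h_\lambda\|_{L^4L^\infty}\lesssim_\epsilon\lambda^{s_*-1+\epsilon}E_\lambda.$$

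By Bernstein's inequality we may assume that $\lambda$ is large. We truncate the part of $v$ due to the charge at frequency $\mu_0$, and the wave part at the higher frequency $\mu_1$. Put $\bar v=v_{\le\mu_0}$ and $Z_\mu(\zeta,t,\cdot)=K^\zeta_\mu*h_t(t)$, and define
$$w_\mu(t,x)=Z_\mu(\bar v(t,x),t,x),\qquad\tilde v=\bar v+\sum_{\mu_0<\mu\le\mu_1}w_\mu,\qquad g=a(\tilde v).$$
Let $\Box=\partial_t^2-g^{ij}\partial_i\partial_j$. The charge enters through the time-independent function
$$V=\ell^2\,\mathsf M_{\mu_0}(\nabla\rho_{\le\mu_0})+\mu_1\sum_{\mu>\mu_0}\mu^{-1}\mathsf M_\mu\rho_\mu.$$

**Lemma 5.2.** The following pointwise bounds hold:
$$|g-a|\lesssim\min\{\mu_0^{\kappa-1},\ \mu_1^{-1}(B+V)\},\tag{5.1}$$
$$|\partial g|\lesssim\ell^{-1},\qquad|\nabla\partial g|\lesssim\ell^{-1}\mu_0B,\tag{5.2}$$
$$|\Box g|+\mu_0^{-1}|\nabla\Box g|\lesssim(\ell^{-2}+\ell^{-1}B)(B+V).\tag{5.3}$$

*Proof.* Use (4.2), Bernstein's inequality, and the equations $v_{tt}=\nabla h_t$ and $h_{tt}=\operatorname{div}(a\nabla h)$. They give
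$$\begin{aligned}|\partial_t^j\nabla^k\bar v|&\lesssim\mu_0^{j+k-1+\kappa}&&(j\le2,\ j+k\ge1),\\|\partial_t^j\nabla^kZ_\mu|&\lesssim\mu^{j+k-1}\min(B,\mu^\kappa)&&(j\le1).\end{aligned}\tag{5.4}$$
All our bounds for $Z_\mu$ also hold for its $\zeta$-derivatives. By the chain rule, the second line of (5.4) therefore holds for $w_\mu$ as well.

It follows that $|v-\tilde v|\lesssim\mu_0^{\kappa-1}$. Using (1.2), it also follows that
$$|\partial\tilde v|\lesssim\mu_1^\kappa\le\ell^{-1},\qquad|\nabla\partial\tilde v|\lesssim\mu_0^{1+\kappa}+\mu_1B\lesssim\ell^{-1}\mu_0B.\tag{5.5}$$
This proves (5.2) and the first bound in (5.1).

For the second bound in (5.1), apply (4.4) with $\zeta=\bar v(t,x)$ when $\mu_0<\mu\le\mu_1$, and with $\zeta=v(t,x)$ when $\mu>\mu_1$. This gives
$$|v-\tilde v|\lesssim\mu_1^{-1}(B+V)+\mu_0^{2\kappa-2}\log\lambda.$$
The last term is $\lesssim\mu_0^{\kappa-3/2}=\mu_1^{-1}$.

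To prove (5.3), fix $(t,x)$ and put $G=g(t,x)$ and $\Box_0=\partial_t^2-G^{ij}\partial_i\partial_j$. By the chain rule and (5.5), at this point the left side of (5.3) is
$$\lesssim|\Box_0\tilde v|+\mu_0^{-1}|\nabla\Box_0\tilde v|+\ell^{-2}B.$$

The components of $\bar v$ satisfy
$$\Box_0\bar v^l=G^{ij}\partial_i(\partial_l\bar v^j-\partial_j\bar v^l)+\partial_lP_{\le\mu_0}\big((a^{ij}-G^{ij})\partial_iv^j\big).$$
The first term is a constant-coefficient combination of $\nabla\rho_{\le\mu_0}$. In the second, $|a(t,y)-G|\lesssim\mu_0^{\kappa-1}+|x-y|^{1-\kappa}$. Hölder's inequality and (4.2) thus give, at $(t,x)$ and for $k=0,1$,
$$|\nabla^k\Box_0\bar v|\lesssim\mu_0^k(\ell^{-2}V+\mu_0^{2\kappa})\lesssim\mu_0^k\ell^{-2}(B+V).$$

For the wave part, differentiate $\mathcal Lh=0$ in time to get
$$\Box_0h_t=\partial_i\partial_j\big((a^{ij}-G^{ij})h_t\big)+\partial_i\big(\partial_ta^{ij}\,\partial_jh-\partial_ja^{ij}\,h_t\big).$$
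The last bracket is $O(B)$ in $L^{2/\kappa}$. Convolving with $K^\zeta_\mu$ gives, at $(t,x)$,
$$|\nabla^k\Box_0Z_\mu|\lesssim\mu^kB\big(\mu^\kappa+\mu|g-a|\big).$$
Each term of $\Box_0w_\mu-(\Box_0Z_\mu)|_{\zeta=\bar v}$ has a derivative on $\bar v$ and at most one time derivative on $Z_\mu$. By (5.4), these terms are $O(\mu^\kappa B)$ and their gradients are $O(\mu^{1+\kappa}B)$. Summing in $\mu$ and using (5.1),
$$\sum_{\mu_0<\mu\le\mu_1}|\nabla^k\Box_0w_\mu|\lesssim\mu_1^kB(\ell^{-1}+B+V).$$
Since $\mu_1/\mu_0\le\ell^{-1}$, this proves (5.3). ∎

*Proof of Proposition 5.1.* Write $f=h_\lambda$ and $E=E_\lambda$. Put $N=\mu_1$ and $\delta=N^{-\epsilon}$. We may assume that $\epsilon$ is small enough that $\ell\le\delta$.

**Step 1: sorting squares by charge.** Tile the plane by squares $Q$ of side $\ell$, and let $Q^*$ be the concentric disc of radius $12\ell$. Define
$$d(Q)=\sup_{\mathfrak m\text{ admissible}}\int_{Q^*}V^2\,d\mathfrak m.$$
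Since $\mu_0\ell\ge1$, the weights in (4.3) with $\mathcal O=Q^*$ and $\mu\ge\mu_0$ have bounded sum over $Q$. The triangle inequality and (1.2) give
$$\Big(\sum_Qd(Q)\Big)^{1/2}\lesssim\ell^2\mu_0^{5/2-s_*}+\mu_1\mu_0^{1/2-s_*}=2.\tag{5.6}$$
In particular $\|Vw\|_{L^2L^2}\lesssim\|w\|_X$. Now
$$\Box f=\mathcal Lf+\partial_ia^{ij}\partial_jf+(a^{ij}-g^{ij})\partial_i\partial_jf,$$
and $\|\nabla^2f\|_X\lesssim\lambda E$. By (4.5) and (5.1),
$$\|\Box f\|_{L^1L^2}\lesssim\ell^{-1}E.\tag{5.7}$$

Let $\mathcal Q_1$ consist of the squares with $d(Q)\le\ell$. For dyadic $n\ge2$, let $\mathcal Q_n$ consist of those with $n\ell/2<d(Q)\le n\ell$. By (5.6), only $O(\log\lambda)$ classes are nonempty, and $\#\mathcal Q_n\lesssim(n\ell)^{-1}$ for $n\ge2$.

Let $\mathcal O_n$ and $\mathcal O_n^*$ be the unions of the $Q$ and of the $Q^*$ over $\mathcal Q_n$. The definition of $X$ gives, for every $n\ge1$,
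$$\int_0^T\|\partial f\|^2_{L^2(\mathcal O_n^*)}\,dt\lesssim E^2/n.\tag{5.8}$$

**Step 2: short intervals.** By (4.1) and (5.7), we can split $[0,T]$ into $O((\delta\ell)^{-1})$ intervals $J$ such that
$$\int_JB^2\,dt\le\delta\ell,\qquad\|\Box f\|_{L^1_JL^2}\le E.$$
Fix $n$. Split each $J$ into intervals $I$ of length $\delta^2\ell/n$, together with at most one shorter interval.

Take one such $I$ and a square $Q\in\mathcal Q_n$. Rescale time and space by $\ell$ about the centre of $Q$. The frequency $\lambda$ becomes $N$, and $\ell\mu_0=N^{1/2}$. By (5.2), hypothesis (3.1) holds with $m=B$.

Over $I$, each ray has speed $\approx1$ and its velocity changes by $O(\delta)$. The image of $dt$ under the ray is therefore a bounded multiple of an admissible measure. For a ray in $Q^*$ we get, in the original variables,
$$\int_IV(x(t))^2\,dt\lesssim d(Q)\lesssim\min(n\ell,1).$$
By (5.3), the rescaled integral in (3.2) is at most a constant times
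$$\int_I(\ell^{-1}+B)(B+V)\,dt\lesssim\delta+\ell^{-1}(|I|\,n\ell)^{1/2}+\delta\ell+(\delta\ell)^{1/2}\lesssim\delta.$$

So Proposition 3.1 applies. Scale back and sum the fourth powers over $Q\in\mathcal Q_n$, using the same time $t_1$ for every $Q$. Bounded overlap of the $Q^*$ and Minkowski's inequality give
$$\|\partial f\|^4_{L^4_IL^\infty(\mathcal O_n)}\lesssim\lambda^3\Big(\min_{t\in I}\|\partial f(t)\|^4_{L^2(\mathcal O_n^*)}+\|\Box f\|^4_{L^1_IL^2}\Big)+\ell^{-4}|I|E^4.$$

**Step 3: summation.** Use (5.8) on the intervals of full length and the energy bound on the shorter ones. This gives
$$\sum_I\min_{t\in I}\|\partial f(t)\|^4_{L^2(\mathcal O_n^*)}\lesssim E^2\cdot\frac n{\delta^2\ell}\cdot\frac{E^2}n+\frac{E^4}{\delta\ell}\lesssim\frac{E^4}{\delta^2\ell}.$$
Thus local energy decay cancels the factor $n$ in the number of intervals. Also
$$\sum_I\|\Box f\|^4_{L^1_IL^2}\le E^3\|\Box f\|_{L^1L^2}\lesssim\ell^{-1}E^4.$$
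Summing over $n$, we obtain
$$\|\partial f\|^4_{L^4L^\infty}\lesssim\lambda^{3+\sigma}\delta^{-2}(\log\lambda)\,E^4.$$
Since $(3+\sigma)/4=s_*-1$, the proposition follows. ∎

## 6. Proof of Theorem 1

**Smooth data.** Let $u_0\in H^\infty$ with $\|u_0\|_{H^s}\le R$. The system is symmetrized by $\operatorname{diag}(a(v),1)$. By the classical theory [K, M], it has a local $H^\infty$ solution, which continues as long as an $H^r$ norm with $r>2$ stays bounded.

Take $M=R+1$ and suppose that (4.1) holds on $[0,T]$, with $T$ small. Lemma 4.3 and Proposition 5.1, with $\epsilon<s-s_*$, give
$$\|u\|_{L^\infty H^s}+\|B-1\|_{L^4}\lesssim\|u_0\|_{H^s},\qquad\|u\|_{L^\infty H^{s+1}}\lesssim\|u_0\|_{H^{s+1}}.\tag{6.1}$$
Hence $\|B\|_{L^2}\lesssim T^{1/4}$. Interpolating $\|u(t)-u_0\|_2\lesssim T$ with (6.1) gives $\|u(t)\|_{H^{s_*}}\le R+CT^{1-s_*/s}$.

For $T\le T(R,s)$, both bounds in (4.1) are therefore strictly improved. By continuity, the solution exists up to time $T(R,s)$ and satisfies (6.1).

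**Rough data.** We use the frequency envelope argument described in [IT]. Let $u^n$ be the solution with datum $P_{\le2^n}u_0$, and set
$$c_n=\sum_{k\ge0}2^{-|n-k|}2^{ks}\|P_{2^k}u_0\|_2.$$
Then $c\in\ell^2$. By (6.1) and Lemma 2.1,
$$\|u^n\|_{L^\infty H^{s+1}}\lesssim2^nc_n,\qquad\|u^{n+1}-u^n\|_{L^\infty L^2}\lesssim2^{-ns}c_n.$$
Thus $2^{ks}\|P_{2^k}(u^{n+1}-u^n)\|_{L^\infty L^2}\lesssim2^{-|n-k|}c_n$. It follows that $u^n$ converges in $C([0,T];H^s)$ to a solution $u$, and
$$\|u-u^n\|_{L^\infty H^s}\lesssim\Big(\sum_{j\ge n}c_j^2\Big)^{1/2}.\tag{6.2}$$
The bounds stated in the theorem pass to the limit.

For fixed $n$, the map $u_0\mapsto u^n$ is continuous into $C([0,T];H^s)$, by interpolation between $L^2$ and $H^{s+1}$. The right side of (6.2) tends to zero uniformly on compact sets of data. Hence $u_0\mapsto u$ is continuous.

Finally, apply Lemma 2.1 with the constructed solution in the role of $\bar u$. This gives uniqueness in $C([0,T];H^s)$ and the Lipschitz bound in $L^2$. ∎

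## 7. Proof of Theorem 2

We use a static charge to build a periodic system of lenses. It cancels the diffraction of a thin pulse, which then steepens according to Burgers' equation. The periodic modulation is related to quasi-phase matching in nonlinear optics.

**Step 1: normalization.** By (A) and surjectivity, $F$ is a diffeomorphism of $\mathbb R^2$. Choose $v_\circ$ with $\nabla^3W(v_\circ)\ne0$. Let $\Psi_0$ be a fixed cutoff times a linear function, chosen so that $\nabla^\perp\Psi_0=F(v_\circ)$ near the origin. Put $b_0=F^{-1}(\nabla^\perp\Psi_0)$. Then $(b_0,0)\in C_c^\infty$ is a stationary solution.

If $F$ is not linear near $0$, we can take $v_\circ$, and hence $\|b_0\|_{H^s}$, arbitrarily small. So the last assertion of the theorem follows from the first, applied with $\varepsilon/2$.

The form of (1.1) is preserved by space-time dilations and by the substitutions $x=Ax'$, $v'=A^Tv$, $W'(v')=W(v)$. The assertion to be proved is invariant under these changes. We may therefore assume
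$$a(v_\circ)=\mathrm{Id},\qquad\gamma:=\partial_1^3W(v_\circ)\ne0,\qquad b_0=v_\circ\text{ on }\mathbb B_3.$$

**Step 2: a Burgers profile.** Choose a nonzero real $w_0\in C_c^\infty(\mathbb R^2_{z,y})$ with $\|w_0\|_{H^s}\le\varepsilon/2$. Solve
$$w_\tau+\tfrac\gamma2ww_z=0,\qquad w(0)=w_0.$$
The solution is smooth until the first time $\tau^*<\infty$ at which $J_\tau=1+\frac\gamma2\tau\partial_zw_0$ has a zero. Before that time, $\|w\|_2$ is constant and
$$\|w_z(\tau)\|_2^2=\iint(\partial_zw_0)^2J_\tau^{-1}\,dz\,dy.$$
The smooth function $J_{\tau^*}\ge0$ vanishes at least quadratically at its zero. By Fatou's lemma, the integral tends to infinity as $\tau\uparrow\tau^*$. Since $s>1$, we can fix $\tau_1<\tau^*$ and $\Xi<\infty$ such that
$$\|q(D_z)w(\tau_1)\|_2\ge3/\varepsilon,\qquad q(k)=\min(|k|,\Xi)^s.\tag{7.1}$$

Let $\eta\in(0,1)$, to be chosen later. Let $\mathcal S_0$ be the class of Schwartz functions whose $z$-frequencies lie in a compact subset of $\mathbb R\setminus\{0\}$. Apply to $w$ an even smooth cutoff in $z$-frequency, with values in $[0,1]$, that removes very low and very high frequencies. This gives a smooth curve $\tilde w(\tau)\in\mathcal S_0$ with
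$$\|\tilde w-w\|_2+\|\partial_z(\tilde w-w)\|_\infty+\|\tilde w_\tau+\tfrac\gamma2\tilde w\tilde w_z\|_2\le\eta\quad\text{on }[0,\tau_1].\tag{7.2}$$

**Step 3: the lenses.** Let $\mathcal A=\frac12(\partial_z^{-1}\partial_y^2+y^2\partial_z)$. At $z$-frequency $k$ it equals $\frac i{2k}(-\partial_y^2+k^2y^2)$, whose eigenvalues are $i\operatorname{sgn}(k)(j+\frac12)$, $j\in\mathbb N_0$. Thus $e^{-\vartheta\mathcal A}$ is real, unitary and $4\pi$-periodic, and it acts smoothly on $\mathcal S_0$. Put
$$\mathcal U(\vartheta,\tau)=e^{-\vartheta\mathcal A}\tilde w(\tau),\qquad\mathcal R(\vartheta,\tau)=\|\mathcal U_\tau+\tfrac\gamma2\mathcal U\mathcal U_z\|_2,$$
$$G(\vartheta)=\sup_{0\le\tau\le\tau_1}\Big(|\mathcal R(\vartheta,\tau)-\mathcal R(0,\tau)|+\|\mathcal U_z(\vartheta,\tau)-\tilde w_z(\tau)\|_\infty\Big).$$
The function $G$ is continuous and periodic, and $G(0)=0$.

Choose $\vartheta_0\in(0,4\pi)$ with $G\le\eta/2$ on $[0,\vartheta_0]$. Then choose a smooth $4\pi$-periodic $\varrho(\vartheta)\ge1$, with $\varrho-1$ supported in $(0,\vartheta_0)$ modulo $4\pi$, such that $\frac\eta2\int_0^{\vartheta_0}\varrho^{3/2}\ge4\pi\max G$. It follows that
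$$\int_0^\Theta G\varrho^{3/2}\,d\vartheta\le\eta\int_0^\Theta\varrho^{3/2}\,d\vartheta\quad\text{for all }\Theta\ge0.\tag{7.3}$$

Given $\beta>0$, define $\vartheta(t')$ and $\tau(t')$, both vanishing at $t'=0$, by
$$\dot\vartheta=\varrho^{-2},\qquad\dot\tau=\beta\varrho^{-1/2}.$$
Dots denote $d/dt'$. The function $K(t')=\varrho^{-4}-\ddot\varrho/\varrho$ is smooth, periodic and independent of $\beta$.

The classical lens transform
$$(\Lambda f)(z,y)=\varrho^{-1/2}f\Big(z+\frac{\dot\varrho}{2\varrho}y^2,\ \frac y\varrho\Big)$$
is unitary and commutes with Fourier multipliers in $z$. Direct differentiation gives
$$\big(\partial_{t'}+\tfrac12\partial_z^{-1}\partial_y^2+\tfrac12Ky^2\partial_z\big)\Lambda=\Lambda\big(\partial_{t'}+\varrho^{-2}\mathcal A\big).$$
Consequently $U(t')=\Lambda\,\mathcal U(\vartheta(t'),\tau(t'))$ satisfies
$$\mathcal P(U):=U_{t'}+\tfrac12\partial_z^{-1}U_{yy}+\tfrac12Ky^2U_z+\tfrac{\gamma\beta}2UU_z=\dot\tau\,\Lambda\big(\mathcal U_\tau+\tfrac\gamma2\mathcal U\mathcal U_z\big).$$
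Note that $d\tau=\beta\varrho^{3/2}d\vartheta$ and $\beta\|U_z\|_\infty=\dot\tau\|\mathcal U_z\|_\infty$. On the interval where $0\le\tau\le\tau_1$, (7.2) and (7.3) therefore give
$$\int\|\mathcal P(U)\|_2\,dt'\le2\eta\tau_1,\qquad\beta\int\|U_z\|_\infty\,dt'\le\tau_1\Big(\sup_{[0,\tau_1]}\|w_z\|_\infty+2\Big)=:C_1.\tag{7.4}$$
The constant $C_1$ is independent of $\eta$ and $\beta$.

**Step 4: the waveguide.** We now let $\lambda\to\infty$ with all previous choices fixed. Implicit constants in $O(\cdot)$ and $o(1)$ may depend on those choices. Set
$$\theta=\mu_0/\lambda,\qquad\alpha=\lambda^{s_*-s-1},\qquad\beta=\alpha\theta^{-2},\qquad t'=t/\ell,\qquad z=\lambda(x_1-t),\qquad y=\mu_0x_2.$$
Then
$$\theta^2=(\lambda\ell)^{-1}=\mu_0^{1/2-s_*},\qquad\alpha(\lambda\mu_0)^{-1/2}=\lambda^{-s}.\tag{7.5}$$
Each of $\theta$, $\alpha$ and $\theta^3/\alpha$ is a negative power of $\lambda$. For the last one, use $\alpha\ge\lambda^{-1}$ and $\sigma<1/3$. The time $t_*$ at which $\tau=\tau_1$ satisfies
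$$t_*=O((\alpha\lambda)^{-1})=O(\lambda^{s-s_*})\to0.$$

Let $L=\lambda^{\epsilon'}$ with $\epsilon'>0$ sufficiently small. Take $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and define
$$\Psi=-\frac{\theta^2}{3\gamma\mu_0}\,\chi(x_1)K(x_1/\ell)\,y^3\chi(y/L),\qquad b=F^{-1}\big(F(b_0)+\nabla^\perp\Psi\big).$$
Then $\operatorname{div}F(b)=0$, so $(b,0)$ is an exact stationary solution. Estimating the $H^1$ and $H^2$ norms directly and interpolating, we find
$$\|b-b_0\|_{H^s}=O(L^C\theta^2\mu_0^{s-1/2})=O(L^C\mu_0^{s-s_*})=o(1).\tag{7.6}$$
For $|x_1|\le1$ and $|y|\le L$,
$$b=v_\circ+\gamma^{-1}\theta^2K(x_1/\ell)\,y^2\,(1,0)+O(L^C\theta^3),\qquad|\nabla b|=O(L^C\lambda\theta^3).\tag{7.7}$$

**Step 5: the approximate solution.** On $[0,t_*]$ put
$$\phi=\alpha\lambda^{-1}(\partial_z^{-1}U)(t',z,y),\qquad\bar u=(\bar v,\bar h)=(b+\nabla\phi,\ \phi_t).$$
For $j\le2$, the function $\theta^{2j}\partial_{t'}^j\partial_z^{-1}U$ is $O((\theta^2+\alpha)^j)$ in every Schwartz seminorm. Hence, in the Schwartz topology in $(z,y)$,
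$$(\nabla\phi,\phi_t)=\alpha\big[(U,0,-U)+o(1)\big].\tag{7.8}$$
We have $U(0)=\tilde w(0)$. By (7.5), (7.6) and (7.8), the datum $u_0=\bar u(0)\in H^\infty$ satisfies
$$\|u_0-(b_0,0)\|_{H^s}\le\sqrt2\,\|w_0\|_{H^s}+o(1)<\varepsilon.$$

The equation $\bar v_t=\nabla\bar h$ holds exactly. The residual in the second equation is
$$r=\phi_{tt}-a^{ij}(\bar v)\partial_i\partial_j\phi-\big(a^{ij}(\bar v)-a^{ij}(b)\big)\partial_ib^j.$$
In the region $|y|,|z|\le L$ we have $x_1/\ell=t'+O(\theta^2L)$. There (7.7) gives
$$a^{11}(\bar v)=1+\theta^2K(t')y^2+\gamma\alpha U+O\big(L^C(\theta^3+\alpha\theta+\alpha^2)\big)$$
and $a(\bar v)=\mathrm{Id}+O(L^C(\theta^2+\alpha))$. Each $x_2$-derivative of $\phi$ is smaller than an $x_1$-derivative by a factor $\theta$. Substituting, we obtain in this region
$$r=-2\alpha\ell^{-1}\mathcal P(U)+\alpha\lambda\,O\big(L^C(\theta^3+\alpha\theta+\alpha^2)\big).$$
Outside this region, both $r$ and the main term are $O(\lambda^{-10})$ in $L^2$, by Schwartz decay.

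For small $\epsilon'$, the error term is $o(\alpha)$ in $L^1([0,t_*];L^2_{z,y})$. By (7.4), (7.5) and (7.8),
$$\|r\|_{L^1L^2_x}\le\lambda^{-s}\big(4\eta\tau_1+o(1)\big),\qquad\|\nabla\bar h\|_{L^1L^\infty}\le C_1+o(1).$$

**Step 6: contradiction.** Suppose that a solution $u\in C([0,\varepsilon];H^s)$ has datum $u_0$ and satisfies $\|u\|_{L^\infty H^s}\le1/\varepsilon$. Then $|v|\le C/\varepsilon$. For large $\lambda$ we have $t_*<\varepsilon$, and Lemma 2.1 gives
$$\|h(t_*)-\bar h(t_*)\|_2\le\lambda^{-s}\big(C_2\eta+o(1)\big),$$
where $C_2$ is independent of $\eta$ and $\lambda$.

Both $\Lambda$ and $e^{-\vartheta\mathcal A}$ are unitary and commute with $q(D_z)$. Using (7.8), (7.2) and (7.1), we conclude that
$$\begin{aligned}\|h(t_*)\|_{H^s}&\ge\lambda^s\|q(D_{x_1}/\lambda)h(t_*)\|_2\\&\ge\|q(D_z)\tilde w(\tau_1)\|_2-\Xi^sC_2\eta-o(1)\\&\ge3/\varepsilon-\Xi^s(C_2+1)\eta-o(1).\end{aligned}$$
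Choose $\eta$ with $\Xi^s(C_2+1)\eta<1/\varepsilon$, and then take $\lambda$ large. The right side exceeds $1/\varepsilon$, a contradiction. ∎
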